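\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{question}[thrm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\ox}{\overline{x}}
\newcommand{\oy}{\overline{y}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rk}{rk}

\title{Determinantal Ideals and Hitting Sets in Small Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lower bounds for constant-depth algebraic circuits are known over every field, but in characteristic $p$ they have not led to general identity testing algorithms.
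The reason is that reductions based on factoring, or on determinantal ideals (Andrews and Forbes, STOC 2022; Dey and Guo, 2025), recover only a Frobenius power of the hard polynomial.

In this work, we prove lower bounds for the Frobenius powers themselves.
Over every field of positive characteristic, we obtain explicit hitting sets of size $2^{\mathrm{poly}(b,\log s)}$ for constant-depth circuits of size $s$ computing polynomials of individual degree at most $b$.
This is quasi-polynomial for polylogarithmic $b$ and subexponential for $b=s^{o(1)}$.
With no restriction on the individual degree, we obtain hitting sets of size $2^{D^{1-\Omega(1)}\mathrm{polylog}(s)}$, where $D$ is the total degree.
We also show that every nonzero polynomial of individual degree $r^{o(1)}$ in the ideal of $r\times r$ minors requires constant-depth circuits of size $2^{r^{\Omega(1)}}$, and likewise for Pfaffian ideals.

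Finally, we show that the oracle reductions of Andrews--Forbes and Dey--Guo do not extend to small characteristic.
They hold whenever the individual degree is below $p$, and they fail at individual degree $p$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A polynomial map is a hitting set generator for a class of circuits exactly when its vanishing ideal contains no nonzero polynomial from that class.
Derandomizing polynomial identity testing (PIT) is therefore a problem about the complexity of ideals; see the survey of Grochow~\cite{Grochow20}.
The usual way to prove that an ideal is hard is through a \emph{closure result}, which turns a circuit for any nonzero member of the ideal into a circuit for one fixed polynomial.
A lower bound for that polynomial then applies to the whole ideal.

\subsubsection*{Principal ideals.}
For principal ideals, closure results are theorems about factoring.
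Kabanets and Impagliazzo~\cite{KI04} combined Kaltofen's factoring theorem~\cite{Kal89} with the designs of Nisan and Wigderson~\cite{NW94} to obtain hitting sets from hard polynomials.
Constant-depth versions were given by Dvir, Shpilka, and Yehudayoff~\cite{DSY09} for small individual degree, and later by Chou, Kumar, and Solomon~\cite{CKS19}.
Together with the superpolynomial lower bounds of Limaye, Srinivasan, and Tavenas~\cite{LST25}, the latter gives subexponential-size hitting sets for constant-depth circuits in characteristic zero or large characteristic.

\subsubsection*{Determinantal ideals.}
Let $I^{\det}_{n,m,r}$ be the ideal generated by the $r\times r$ minors of an $n\times m$ matrix of variables.
Grochow~\cite[Conjecture~6.3]{Grochow20} conjectured that an oracle for any nonzero $f\in I^{\det}_{n,n,n/2}$ allows small constant-depth circuits to compute a determinant of order $n^{\Theta(1)}$.
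Andrews and Forbes~\cite{AF22} proved this for approximate computation, for every $r$ and with a determinant of order $\Theta(r^{1/3})$.
They deduced that low-rank matrices hit constant-depth circuits.
Dey and Guo~\cite{DG25} made the reduction exact when $f$ has polynomial degree.
Both papers also treat Pfaffian ideals, and both need the characteristic to be zero or large.

\subsubsection*{Small characteristic.}
In characteristic $p$, all of these reductions produce a circuit for $P^q$ in place of the hard polynomial $P$, where $q$ is a power of $p$.
The same happens in the recent factoring theorem for constant-depth circuits~\cite{BKRRSS25}.
Andrews~\cite{And20} showed how to extract $p$-th roots, but at a cost exponential in the number of variables.
Thus, although Forbes~\cite{For24} extended the lower bounds of~\cite{LST25} to all fields, the consequences for PIT did not follow.
The recent superpolynomial lower bounds for general circuits (see~\cite{Raz26} for an account) meet the same difficulty.

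Frobenius powers do not arise if the polynomial being tested has individual degree below $p$.
To the best of our knowledge, no subexponential-size hitting set for circuits of arbitrary constant depth has been published beyond this threshold, even for individual degree two in characteristic two.
This leads to the following question, whose first part is posed in~\cite{DG25}.

\begin{question}\label{question:main}
Do the reductions of~\cite{AF22,DG25} extend to small characteristic?
If not, can their consequences for lower bounds and PIT still be obtained?
\end{question}

\subsection{Main Results}

We answer the first part of Question~\ref{question:main} negatively.
We answer the second part positively for individual degrees up to a small power of the main parameter.
The case of unrestricted degree is only partly resolved.

Throughout, $\F$ is a field of characteristic $p>0$, and $q$ denotes a power of $p$, possibly $1$.
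A polynomial is \emph{$(s,\Delta)$-easy} if it is computed, or approximately computed, by a circuit of size at most $s$ and product-depth at most $\Delta$.
We always assume $s\geq4$ and $\Delta\geq1$, and $\log$ is taken to base $2$.

Our results depend on the degrees of $f$ only through one of its monomials.
For $f\neq0$, let $\nu_q(f)$ be the number of variables with exponent at least $pq$ in the leading monomial of $f$, minimized over all lexicographic orders.
Thus $\nu_q(f)=0$ if $f$ has individual degree below $pq$, and $\nu_q(f)\leq\deg(f)/(pq)$ in general.

\begin{thrm}[Theorem~\ref{thrm:hitting} and Corollary~\ref{cor:hitting}]\label{thrm:main_pit}
For every $\Delta$ there is a constant $c$, independent of $\F$, such that the following holds for all $q$, $k$ and $s\geq N$.
There is an explicit hitting set of size $s^{ck}\cdot2^{(q\log s)^c}$ for the nonzero $(s,\Delta)$-easy polynomials $f$ in $N$ variables with $\nu_q(f)\leq k$.
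In particular, there are explicit hitting sets
\begin{itemize}
\item of size $2^{(b\log s)^c}$ for those of individual degree at most $b$, and
\item of size $2^{O(D^{1-1/(c+1)}\log^cs)}$ for those of total degree at most $D$.
\end{itemize}
\end{thrm}

The points may lie in an extension of $\F$.
No condition is imposed on the degrees of the intermediate gates.

Next, let $I^{\mathrm{pfaff}}_{2n,2r}$ be the ideal generated by the $2r\times2r$ principal Pfaffians of a generic $2n\times2n$ alternating matrix.

\begin{thrm}[Theorem~\ref{thrm:det} and Corollary~\ref{cor:pfaff}]\label{thrm:main_det}
For every $\Delta$ there is a constant $c$, independent of $\F$, such that every nonzero $(s,\Delta)$-easy polynomial $f$ in $I^{\det}_{n,m,r}$ or in $I^{\mathrm{pfaff}}_{2n,2r}$ satisfies
\[
r\leq\nu_q(f)+(q\log s)^c\qquad\text{for every }q.
\]
In particular, if $f$ has individual degree at most $b$, then $s\geq2^{r^{1/c}/b}$.
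\end{thrm}

Our last result shows that Theorem~\ref{thrm:main_det} cannot be proved by an oracle reduction to the determinant.

\begin{thrm}[Informal version of Theorems~\ref{thrm:oracle_yes} and~\ref{thrm:oracle_no}]\label{thrm:main_oracle}
Let $\F$ be infinite and let $f\in I^{\det}_{n,m,r}$ be nonzero.
\begin{enumerate}
\item If $f$ has individual degree below $p$, then a depth-three $f$-oracle circuit of size $\mathrm{poly}(n,m,\deg f)$ computes the $t\times t$ determinant for some $t=\Theta(r^{1/3})$.
\item If $f$ is a $p$-th power, then constant-depth $f$-oracle circuits need size $2^{t^{\Omega(1)}}$ to compute the $t\times t$ determinant, even approximately.
\end{enumerate}
\end{thrm}

The $p$-th power of an $r\times r$ minor has degree $pr$ and individual degree $p$.
Hence the threshold in the first part is sharp, and the determinantal theorems of~\cite{AF22,DG25} are false in every fixed positive characteristic.

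\subsection{Proof Overview}

We never extract a $p$-th root.
Instead, we define rank measures $\rho_q$, one for each $q$, that satisfy
\[
\rho_q(P^q)=\rho_1(P).
\]
The variables are split into two groups $\ox$ and $\oy$.
They act on a space spanned by exponent vectors, with $x_i$ raising an exponent and $y_i$ lowering one.
The measure $\rho_q(g)$ is the rank of the action of $g$, where the graded pieces are counted with geometrically decreasing weights.
Dividing the rate of decrease by $q$ compensates exactly for the Frobenius map.

The rates for the two groups are in the ratio $1:\sqrt2$.
Since $\sqrt2$ is badly approximable, a moderately high power of any nonconstant bihomogeneous polynomial of low degree has negligible measure.
Modulo such powers, every gate of a constant-depth circuit has low degree.
The degree bound is polynomial in $q$, which is the source of the restriction in our theorems.
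On the other hand, a product of Vandermonde matrices and diagonal matrices of variables has an entry $P$ of high degree and large measure.
So $P^q$ is hard.

To apply this to an ideal, we perturb one coordinate of a generator at a time.
The resulting multiplicity is bounded by the degree in that one coordinate, rather than by the total degree.
For determinantal ideals, this step replaces the straightening law and the isolation lemma used in~\cite{DG25}.

Several ingredients come from earlier work.
The measure is a weighted form of shifted partial derivatives~\cite{Kay12}.
Lopsided weights with ratio $\sqrt2$ are from~\cite{LST25}, and Amireddy, Garg, Kayal, Saha, and Thankey~\cite{AGKST23} showed that such an imbalance can be exploited with shifted partials.
Expanding products through power sums goes back to Shpilka and Wigderson~\cite{SW01}.
Transferring a rank bound from characteristic zero by treating scalars as indeterminates is an idea of~\cite{For24}.
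The generator of Section~\ref{sec:pit} is that of~\cite{KI04} with some coordinates left free, and the extraction of $P^q$ from a binomial expansion follows~\cite{AF22}.

\section{Preliminaries}\label{sec:prelims}

Extending the field preserves the hypotheses of our lower bounds and hitting set results.
We therefore assume that $\F$ is algebraically closed, except in Theorem~\ref{thrm:oracle_yes}.
We write $\mathbf e_i$ for a standard basis vector and $E_{i,j}=\mathbf e_i\mathbf e_j^\top$.

\subsection{Circuits and Branching Programs}

The size of a circuit counts its gates and wires.
Gates have unbounded fan-in, and the wires and the output may be scaled by field elements.
The \emph{product-depth} is the largest number of product gates on a path.
A circuit of size $s$ and product-depth $\Delta$ computes a polynomial of degree at most $s^\Delta$.
An \emph{$f$-oracle circuit} may also contain gates that evaluate $f$ on their inputs.

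\begin{defn}
A circuit over $\F(\e)$ \emph{approximately computes} $f$ if it computes $f+\e E$ for a polynomial $E$ with coefficients in $\F[[\e]]$.
\end{defn}

A \emph{homogeneous algebraic branching program} (ABP) of degree $d\geq2$ is a layered graph with one source, one sink and $d$ layers of edges, each edge being labeled by a linear form.
It computes the sum, over all paths from the source to the sink, of the product of the labels.
The remaining vertices are called \emph{inner}.
If $P$ has such an ABP with at most $R$ inner vertices, then
\begin{equation}\label{eq:abp}
P=\mathbf a\,(I-A)^{-1}\mathbf a',
\end{equation}
where $A$ is a strictly upper triangular $R\times R$ matrix, $\mathbf a$ is a row vector, $\mathbf a'$ is a column vector, and all their entries are linear forms.
Taking a Schur complement gives the following form of Valiant's construction~\cite{Val79}:
\begin{equation}\label{eq:valiant}
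W=\begin{pmatrix}I-A&\mathbf a'\\-\mathbf a&1\end{pmatrix}
\quad\text{satisfies}\quad W(0)=I\quad\text{and}\quad\det W=1+P.
\end{equation}

\subsection{Perturbing One Coordinate}

Let $\G=(\G_1,\dots,\G_N)$ be a polynomial map, whose variables we call \emph{seeds}.
Coordinate $i$ is \emph{free} if $\G_i=\xi+\G_i'$, where the seed $\xi$ occurs neither in $\G_i'$ nor in any other coordinate.

\begin{lem}\label{lem:hybrid}
Let $f\in\F[z_1,\dots,z_N]$ be nonzero and $(s,\Delta)$-easy, with leading monomial $z_1^{e_1}\cdots z_N^{e_N}$ in some lexicographic order.
Suppose $f\circ\G=0$.
Then there are a coordinate $i$ that is not free, an $(s,\Delta)$-easy polynomial $g$, and an integer $1\leq t\leq e_i$ such that
\[
g(\G+\tau\mathbf e_i)=\tau^t\Psi,\qquad\Psi|_{\tau=0}\neq0,
\]
where $\tau$ is a new variable and $\Psi$ is a polynomial in $\tau$ and the seeds.
\end{lem}

\begin{proof}
We may assume that the order is $z_1>\dots>z_N$.
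Put $f_0=f$, and let $f_i$ be the coefficient of $z_i^{e_i}$ in $f_{i-1}$.
Then $\deg_{z_i}f_{i-1}=e_i$, and $f_N$ is a nonzero constant.

Each $f_i$ is $(s,\Delta)$-easy.
Indeed, take a circuit for $f_{i-1}+\e E$ and replace $\e$ by $\e^L$ with $L>\deg E$.
Then substitute $z_i=1/\e$ and scale the output by $\e^{e_i}$.

Choose $i$ with $f_{i-1}\circ\G=0$ and $f_i\circ\G\neq0$, and put $g=f_{i-1}$.
As a polynomial in $\tau$, $g(\G+\tau\mathbf e_i)$ has degree $e_i$, leading coefficient $f_i\circ\G$, and constant term zero.
This gives the factorization.
If coordinate $i$ were free, this nonzero polynomial would be obtained from $g\circ\G=0$ by the substitution $\xi\mapsto\xi+\tau$, which is impossible.
\end{proof}

\subsection{Isolating a Frobenius Power}

\begin{lem}\label{lem:binomial}
Let $P$ be homogeneous of degree $d\geq1$, and let $H$ be a polynomial in $\tau$ and the variables of $P$ with $H(0)\neq0$.
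Let $t\geq1$, and let $q'$ be the largest power of $p$ dividing $t$.
Then the coefficient of $\tau^{t-q'}$ in $(\tau-P)^tH$ has, as its homogeneous component of degree $q'd$, a nonzero scalar multiple of $P^{q'}$.
\end{lem}

\begin{proof}
Write $H=\sum_jH_j\tau^j$.
The coefficient equals $\sum_{j\geq q'}\binom tj(-P)^jH_{j-q'}$.
Its component of degree $q'd$ is $\binom t{q'}H(0)(-P)^{q'}$.
By Lucas's theorem, $\binom t{q'}\equiv t/q'\not\equiv0\pmod p$.
\end{proof}

\section{Frobenius Powers}\label{sec:frob}

In this section we construct a polynomial with a small ABP whose Frobenius powers are hard for constant-depth circuits.
Let $\ox=(x_1,\dots,x_\ell)$ and $\oy=(y_1,\dots,y_\ell)$, and fix a real number $\eta\geq1$.
The values of $\ell$ and $\eta$ are chosen in Section~\ref{sec:hard}.
A polynomial is \emph{bihomogeneous of bidegree $(a_1,a_2)$} if it is homogeneous of degree $a_1$ in $\ox$ and of degree $a_2$ in $\oy$.

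\subsection{A Weighted Rank}

The following definitions make sense over any field $\K$, including fields of characteristic zero.
Let $M^{(q)}$ be the $\K$-vector space with basis $[\alpha,\beta]$, where $\alpha,\beta\in\{0,\dots,2q-1\}^\ell$.
Put
\[
x_i\cdot[\alpha,\beta]=[\alpha+\mathbf e_i,\beta],\qquad
y_i\cdot[\alpha,\beta]=[\alpha,\beta-\mathbf e_i],
\]
where a symbol with an entry out of range is zero.
These operators commute, so $M^{(q)}$ is a $\K[\ox,\oy]$-module.
It is annihilated by the ideal $\mathfrak b_q=(x_1^{2q},\dots,x_\ell^{2q},y_1^{2q},\dots,y_\ell^{2q})$.

For $u,v\in\Z$, let $M_{u,v}$ be the span of the $[\alpha,\beta]$ with $\sum_i\alpha_i=u$ and $\sum_i\beta_i=v$.
Define
\[
\mu_q(u,v)=C_q\exp\bigl(-\eta(u+\sqrt2\,v)/q\bigr),
\]
where $C_q$ is chosen so that $\sum_{u,v}\mu_q(u,v)\dim M_{u,v}=1$.
Thus $\mu_q$ gives a probability distribution on the basis, under which the $2\ell$ entries of $(\alpha,\beta)$ are independent.

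\begin{defn}[Weighted rank]
Let $A$ be a $k'\times k$ matrix whose entries are bihomogeneous of bidegree $(a_1,a_2)$.
Define
\begin{gather*}
w(A)=\eta(a_1-\sqrt2\,a_2)/q,\\
\rk_q(A)=\sum_{u,v\in\Z}\mu_q(u,v)\rank\bigl(A\colon M_{u,v}^k\to M_{u+a_1,v-a_2}^{k'}\bigr),\qquad
\rho_q(A)=e^{-w(A)/2}\rk_q(A).
\end{gather*}
A polynomial is regarded as a $1\times1$ matrix.
\end{defn}

We will use the identity
\begin{equation}\label{eq:shift}
\mu_q(u,v)=e^{w(A)}\mu_q(u+a_1,v-a_2).
\end{equation}

\begin{lem}\label{lem:basic}
Let $g$ and $h$ be bihomogeneous polynomials.
\begin{enumerate}
\item We have $\rho_q(1)=1$. The value $\rho_q(g)$ is unchanged by nonzero scalars and depends only on $g$ modulo $\mathfrak b_q$.
\item If $g$ and $h$ have the same bidegree, then $\rho_q(g+h)\leq\rho_q(g)+\rho_q(h)$.
\item We have $\rho_q(gh)\leq e^{-|w(h)|/2}\rho_q(g)$.
\item Suppose the coefficients of $g$ lie in a subring of $\K$, and $\phi$ is a homomorphism from this subring to a field. Then $\rho_q(\phi(g))\leq\rho_q(g)$, with equality if $\phi$ is injective.
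\end{enumerate}
\end{lem}

\begin{proof}
The first two items are immediate.
For the third, applying $g$ before $h$ gives $\rk_q(gh)\leq\rk_q(g)$.
Applying $h$ before $g$ and using~\eqref{eq:shift} gives $\rk_q(gh)\leq e^{w(h)}\rk_q(g)$.
Hence $\rho_q(gh)\leq e^{-w(h)/2}\min(1,e^{w(h)})\rho_q(g)$, as claimed.
For the fourth, the minors of the matrices representing $g$ are integer polynomials in the coefficients of $g$.
\end{proof}

The next lemma is the reason for the factor $1/q$ in the weights.

\begin{lem}\label{lem:frobenius}
If $P\in\F[\ox,\oy]$ is bihomogeneous, then $\rho_q(P^q)=\rho_1(P)$.
\end{lem}

\begin{proof}
Let $Q=P(x_1^q,\dots,x_\ell^q,y_1^q,\dots,y_\ell^q)$.
Raising its coefficients to the $q$-th power gives $P^q$, so $\rho_q(P^q)=\rho_q(Q)$ by Lemma~\ref{lem:basic}(4).

Write $(\alpha,\beta)=(\alpha',\beta')+q(\alpha'',\beta'')$, where $\alpha',\beta'\in\{0,\dots,q-1\}^\ell$ and $\alpha'',\beta''\in\{0,1\}^\ell$.
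For fixed $(\alpha',\beta')$, the corresponding basis vectors span a copy of $M^{(1)}$, on which $x_i^q$ and $y_i^q$ act as $x_i$ and $y_i$ act on $M^{(1)}$.
Conditioned on $(\alpha',\beta')$, the distribution $\mu_q$ is $\mu_1$ on this copy.
Averaging over the copies gives $\rk_q(Q)=\rk_1(P)$.
Finally, the value of $w(Q)$ at parameter $q$ equals the value of $w(P)$ at parameter $1$.
\end{proof}

\subsection{The Weighted Rank of Constant-Depth Circuits}

Fix a real number $\lambda\geq1$ and put $\Lambda=\lceil4q\lambda\rceil$.
Call a bihomogeneous polynomial $g$ of positive degree \emph{negligible} if $\rho_q(g)\leq e^{-\lambda}$.

\begin{lem}\label{lem:nilpotent}
Let $k\geq1$ be an integer, and let $h\in\K[\ox,\oy]$ have degree at most $k$ and constant term zero.
There is a set $\mathcal N_h$ of at most $2k^2$ negligible polynomials that generate an ideal containing $h^{2\Lambda k^3}$.
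\end{lem}

\begin{proof}
The polynomial $h$ has at most $k(k+3)/2\leq2k^2$ bihomogeneous components.
If $g$ is one of them, of bidegree $(a_1,a_2)$, then
\[
|a_1-\sqrt2\,a_2|=\frac{|a_1^2-2a_2^2|}{a_1+\sqrt2\,a_2}\geq\frac1{2k}.
\]
So $|w(g)|\geq1/(2kq)$, and Lemma~\ref{lem:basic}(3) gives $\rho_q(g^{\Lambda k})\leq e^{-\Lambda/(4q)}\leq e^{-\lambda}$.
Let $\mathcal N_h$ consist of these powers $g^{\Lambda k}$.
Any product of $2\Lambda k^3$ components of $h$ contains some component at least $\Lambda k$ times.
\end{proof}

From now on, put $\gamma=\gamma(\Delta)=3\cdot16^{-\Delta}$.

\begin{prop}\label{prop:upper}
Let $F\in\K[\ox,\oy]$ be computed by a circuit of size $s$ and product-depth at most $\Delta$ over any field $\K$.
Put $k_*=(10q\lambda)^{1/\gamma}$.
Every bihomogeneous component $F^*$ of $F$ of degree greater than $k_*$ satisfies
\[
\rho_q(F^*)\leq2sk_*^2e^{-\lambda}.
\]
\end{prop}

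\begin{proof}
We first pass to characteristic zero.
Replace every scalar of the circuit by a new indeterminate, and add a further new indeterminate to each factor of each product gate.
Denote all these indeterminates by $\overline c$.
The new output has coefficients in $\Z[\overline c]$ and specializes to $F$.
By Lemma~\ref{lem:basic}(4), it suffices to prove the bound for this output over $\mathbb Q(\overline c)$.
Every factor of a product gate now has a nonzero constant term with respect to $\ox,\oy$.

Define $k_0=1$ and $k_j=(2\Lambda)^5k_{j-1}^{16}$.
Since $2\Lambda\leq10q\lambda$, we have $k_\Delta=(2\Lambda)^{(16^\Delta-1)/3}\leq k_*$.
We process the gates in topological order and build an ideal $\mathfrak a$ generated by negligible polynomials.
We maintain that each processed gate of product-depth $j$ is congruent modulo $\mathfrak a$ to a polynomial of degree at most $k_j$.
Input gates and addition gates need no new generators.

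Consider a product gate of product-depth $j$, and put $k=k_{j-1}$.
Elements of $\mathfrak a$ have constant term zero.
So the gate is congruent to a scalar multiple of $\prod_i(1+h_i)$, where each $h_i$ has degree at most $k$ and constant term zero.
Add every set $\mathcal N_{h_i}$ to the generators of $\mathfrak a$, and put
\[
L=\sum_i\ \sum_{1\leq a<2\Lambda k^3}\frac{(-1)^{a-1}}a\,h_i^a.
\]
The polynomial $L$ has constant term zero and degree at most $k'=2\Lambda k^4$.
Add $\mathcal N_L$ to the generators as well.
In the $\mathbb Q$-algebra $\mathbb Q(\overline c)[\ox,\oy]/\mathfrak a$, the elements $h_i$ and $L$ are nilpotent, and $L$ is the sum of the formal logarithms of the $1+h_i$.
Hence
\[
\prod_i(1+h_i)\equiv\sum_{0\leq a<2\Lambda(k')^3}\frac{L^a}{a!}\pmod{\mathfrak a}.
\]
The right side has degree at most $2\Lambda(k')^4=k_j$, as required.

We added at most $2k_\Delta^2$ generators for each product gate and for each wire entering one.
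So $\mathfrak a$ has at most $2sk_*^2$ generators.
They are bihomogeneous, and the output is congruent to a polynomial of degree at most $k_*$, so $F^*\in\mathfrak a$.
Thus $F^*$ is a sum of one bihomogeneous multiple of each generator.
Lemma~\ref{lem:basic}(2) and~(3) give the bound.
\end{proof}

\subsection{A Branching Program of Large Weighted Rank}\label{sec:hard}

For an integer $d\geq2$, set
\[
\eta=\ln(8d),\qquad\ell=(8d)^5.
\]

\begin{prop}\label{prop:hard}
There is a bihomogeneous polynomial $P_d\in\F[\ox,\oy]$ of degree $d$ that has a homogeneous ABP with at most $(8d)^6$ inner vertices and satisfies $\rho_1(P_d)\geq(8d)^{-6}$.
\end{prop}

\begin{proof}
We work with $q=1$.
The plan is to multiply $d$ matrices of linear forms, each of which acts almost injectively.

\emph{Two kinds of layers.}
Let $k'\leq k\leq\ell$.
Let $G$ be a $k'\times k$ Vandermonde matrix with distinct nodes and columns $G_1,\dots,G_k$.
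Any $S$ of its columns have rank $\min(k',S)$.

An \emph{$x$-layer} is the $k'\times k$ matrix $G\operatorname{diag}(x_1,\dots,x_k)$.
Its image is spanned by the vectors $G_j\otimes[\alpha,\beta]$ with $j\leq k$ and $\alpha_j=1$.
By~\eqref{eq:shift}, its value of $\rk_1$ is $e^\eta\,\E\min(k',S)$, where $S=\sum_{j\leq k}\alpha_j$ and the expectation is over $\mu_1$.

A \emph{$y$-layer} is the $k\times k'$ matrix $\operatorname{diag}(y_1,\dots,y_k)G^\top$.
It acts by
\[
\mathbf v\otimes[\alpha,\beta]\longmapsto\sum_{j\leq k,\ \beta_j=1}(G_j^\top\mathbf v)\,\mathbf e_j\otimes[\alpha,\beta-\mathbf e_j].
\]
The images for different $[\alpha,\beta]$ involve disjoint sets of coordinates.
So its value of $\rk_1$ is $\E\min(k',S)$, where now $S=\sum_{j\leq k}\beta_j$.

In both cases $S$ is binomial with $k$ trials and success probability $\theta/(1+\theta)$.
Here $\theta=e^{-\eta}$ for an $x$-layer and $\theta=e^{-\sqrt2\eta}$ for a $y$-layer, so $\theta\leq1/(8d)$.

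\emph{Choice of layers.}
Put $\sigma_0=0$.
For $i=1,\dots,d$, if $\sigma_{i-1}\leq0$, let $A_i$ be an $x$-layer and put $\sigma_i=\sigma_{i-1}+\eta$.
Otherwise let $A_i$ be a $y$-layer and put $\sigma_i=\sigma_{i-1}-\sqrt2\eta$.
Then $-\sqrt2\eta<\sigma_i\leq\eta$ for all $i$.
Set
\[
K=(8d)^3,\qquad\kappa_i=Ke^{-\sigma_i},\qquad k_i=\lceil\kappa_i\rceil,
\]
and take $A_i$ to have shape $k_i\times k_{i-1}$.
We have $(8d)^2\leq\kappa_i\leq k_i\leq\ell$ and $w(A_i\cdots A_1)=\sigma_i$.

\emph{Each layer has a small kernel.}
Fix $i$, and let $\kappa'<\kappa$ be the two numbers $\kappa_{i-1},\kappa_i$.
Then $\kappa'=\theta\kappa$, $k'=\lceil\kappa'\rceil$ and $k=\lceil\kappa\rceil$.
The variable $S$ has mean at least $(1-\theta)\kappa'$ and variance at most $k\theta\leq2\kappa'$.
Therefore
\[
\E\min(k',S)\geq\min(k',\E S)-\E|S-\E S|
\geq(1-\theta)\kappa'-\sqrt{2\kappa'}
\geq\Bigl(1-\frac3{8d}\Bigr)\kappa'.
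\]
For an $x$-layer $\kappa'=\kappa_i$, and for a $y$-layer $\kappa'=\kappa_{i-1}$.
In both cases we obtain $e^{\sigma_{i-1}}\rk_1(A_i)\geq(1-\frac3{8d})K$.
Also $e^{\sigma_{i-1}}k_{i-1}\leq K+8d\leq(1+\frac1{8d})K$.
Hence
\begin{equation}\label{eq:kernel}
e^{\sigma_{i-1}}\bigl(k_{i-1}-\rk_1(A_i)\bigr)\leq\frac K{2d}.
\end{equation}

\emph{The product.}
The nullity of a composition is at most the sum of the nullities of its factors.
Apply this to $A_d\cdots A_1$ on $M_{u,v}^K$, multiply by $\mu_1(u,v)$, and sum over $(u,v)\in\Z^2$.
By~\eqref{eq:shift}, the contribution of $A_i$ is the left side of~\eqref{eq:kernel}.
So $\rk_1(A_d\cdots A_1)\geq K/2$.

The product has at most $K\ell$ entries, and its value of $\rk_1$ is at most the sum of the values on its entries.
Thus some entry $P_d$ satisfies $\rk_1(P_d)\geq1/(2\ell)$.
Since $\sigma_d\leq\eta$, we get $\rho_1(P_d)\geq(8d)^{-1/2}/(2\ell)\geq(8d)^{-6}$.
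The matrices $A_i$ give an ABP for $P_d$ with at most $(d-1)\ell\leq(8d)^6$ inner vertices.
\end{proof}

\subsection{The Lower Bound}

We are now ready to prove the main theorem of this section.

\begin{thrm}\label{thrm:frobenius}
Let $F$ be computed over $\F(\e)$ by a circuit of size $s$ and product-depth at most $\Delta$.
Suppose the homogeneous component of $F$ of degree $qd$ is congruent modulo $\mathfrak b_q$ to $\delta P_d^q+\e E$, where $\delta\in\F^\times$ and $E$ has coefficients in $\F[[\e]]$.
Then
\[
s\geq(8d)^{-8}\exp\Bigl(\frac{d^\gamma}{10q}\Bigr).
\]
\end{thrm}

\begin{proof}
Let $F^*$ be the component of $F$ with the same bidegree as $P_d^q$.
Apply Lemma~\ref{lem:basic}(1), and then Lemma~\ref{lem:basic}(4) with $\e\mapsto0$.
With Lemma~\ref{lem:frobenius} and Proposition~\ref{prop:hard}, this gives
\[
\rho_q(F^*)\geq\rho_q(P_d^q)=\rho_1(P_d)\geq(8d)^{-6}.
\]
Take $\lambda=\ln s+8\ln(8d)$ in Proposition~\ref{prop:upper}.
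If $d>k_*$, then $\rho_q(F^*)\leq2d^2(8d)^{-8}<(8d)^{-6}$, a contradiction.
So $d^\gamma\leq10q\lambda$, which is the claim.
\end{proof}

The applications use the theorem in the following form.

\begin{cor}\label{cor:multiple}
Let $H\in\F[\tau,\ox,\oy]$ satisfy $H(0)\neq0$, and let $1\leq t<pq$.
If $(\tau-P_d)^tH$ is $(S,\Delta)$-easy, then
\[
d^\gamma\leq10q\bigl((\Delta+3)\ln S+8\ln(8d)\bigr).
\]
In particular, if $S\leq(sd)^{O(1)}$, then $d\leq(q\log s)^{O_\Delta(1)}$.
\end{cor}

\begin{proof}
Let $q'$ be the largest power of $p$ dividing $t$.
Since $t<pq$, we have $q'\leq q$.
The approximating circuit computes a polynomial of degree at most $S^\Delta$.
By interpolation, its coefficient of $\tau^{t-q'}$ is a linear combination of $S^\Delta+1$ of its values at constants $\tau\in\F$.
This coefficient has a circuit of size at most $S^{\Delta+3}$ and product-depth at most $\Delta$.
By Lemma~\ref{lem:binomial}, Theorem~\ref{thrm:frobenius} applies to it with $q'$ in place of $q$, and gives the inequality.
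The last statement follows from $\ln(8d)=O_\Delta(d^{\gamma/2})$ and $q\log s\geq2$.
\end{proof}

\section{Determinantal Ideals}\label{sec:det}

Let $Z$ be an $n\times m$ matrix of variables.
Given an integer $R\geq0$ and a set $J$ of positions of $Z$, define the map
\[
\G_{R,J}=BC+U.
\]
Here $B$ and $C$ are matrices of seeds of shapes $n\times R$ and $R\times m$, and $U$ has a new seed in each position of $J$ and zeros elsewhere.
The coordinates in $J$ are free, and every matrix in the image has rank at most $R+|J|$.

\subsection{Expressing Algebraic Branching Programs as Perturbations}

The following lemma holds over any infinite field.

\begin{lem}\label{lem:embed}
Suppose $g(\G_{R,J}+\tau E_{i,j})=\tau^t\Psi(B,C,U,\tau)$ with $\Psi|_{\tau=0}\neq0$.
Let $P$ have a homogeneous ABP with at most $R$ inner vertices.
Then there is a matrix $L$, whose entries are affine forms in $\tau$ and the variables of $P$, such that
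\[
g(L)=(\tau-P)^tH\quad\text{with}\quad H(0)\neq0.
\]
\end{lem}

\begin{proof}
Choose constant matrices with $\Psi(B_0,C_0,U_0,0)\neq0$.
Write $P$ as in~\eqref{eq:abp}, and put
\[
B_1=B_0(I-A)+\mathbf e_i\mathbf a,\qquad
C_1=C_0+(I-A)^{-1}\mathbf a'\mathbf e_j^\top.
\]
These matrices have polynomial entries, and they equal $B_0$ and $C_0$ at the origin.
Their product is
\[
B_1C_1=B_0(I-A)C_0+B_0\mathbf a'\mathbf e_j^\top+\mathbf e_i\mathbf aC_0+PE_{i,j}.
\]
So $L=B_1C_1+U_0+(\tau-P)E_{i,j}$ has affine entries.
The hypothesis gives $g(L)=(\tau-P)^tH$ with $H=\Psi(B_1,C_1,U_0,\tau-P)$, and $H(0)=\Psi(B_0,C_0,U_0,0)\neq0$.
\end{proof}

\subsection{Hardness of the Ideal}

\begin{thrm}\label{thrm:det}
Let $f\in\F[Z]$ be nonzero and $(s,\Delta)$-easy.
Suppose $f$ vanishes on all matrices of rank less than $r$, as every element of $I^{\det}_{n,m,r}$ does.
Then $r\leq\nu_q(f)+(q\log s)^{O_\Delta(1)}$ for every $q$.
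\end{thrm}

\begin{proof}
Fix a lexicographic order attaining $\nu_q(f)$.
Let $J$ be the set of positions with exponent at least $pq$ in the leading monomial, and put $R=r-1-|J|$.
If $R<16^6$, the claim holds because $q\log s\geq2$.
Otherwise let $d=\lfloor R^{1/6}/8\rfloor\geq2$, so that $P_d$ has an ABP with at most $R$ inner vertices.

We have $f\circ\G_{R,J}=0$.
Lemma~\ref{lem:hybrid} provides an $(s,\Delta)$-easy polynomial $g$ and a position outside $J$ for which the hypothesis of Lemma~\ref{lem:embed} holds with $1\leq t<pq$.
Hence $g(L)=(\tau-P_d)^tH$ with $H(0)\neq0$.

The circuit for $g$ has at most $s$ inputs, and each entry of $L$ is an affine form in $2\ell+1$ variables.
So $g(L)$ is $(O(s\ell),\Delta)$-easy.
By Corollary~\ref{cor:multiple}, $d\leq(q\log s)^{O_\Delta(1)}$.
The theorem follows since $r-|J|=R+1=O(d^6)$.
\end{proof}

If $f$ has individual degree at most $b$, take $q$ to be the largest power of $p$ not exceeding $b$.
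Then $\nu_q(f)=0$, which gives the last assertion of Theorem~\ref{thrm:main_det}.

\subsection{Computing the Determinant with an Oracle}

We first show that the theorem of~\cite{DG25} holds under a bound on the individual degree alone.

\begin{thrm}\label{thrm:oracle_yes}
Let $\F$ be infinite, and let $f\in I^{\det}_{n,m,r}$ be nonzero of individual degree below $p$.
Let $P$ have a homogeneous ABP with at most $r-1$ inner vertices.
Then $P$ is a linear combination of at most $(\deg f+1)^2$ values of $f$ at matrices of affine forms.
\end{thrm}

\begin{proof}
The identity $f\circ\G_{r-1,J}=0$ holds for $J=\emptyset$ and fails when $J$ contains every position.
Take $J$ maximal such that it holds, and take $(i,j)\notin J$.
Then $f(\G_{r-1,J}+\tau E_{i,j})$ is nonzero, vanishes at $\tau=0$, and has degree below $p$ in $\tau$.
By Lemma~\ref{lem:embed}, $f(L)=(\tau-P)^tH$ with $1\leq t<p$ and $H(0)\neq0$.

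Now Lemma~\ref{lem:binomial} applies with $q'=1$.
One interpolation extracts the coefficient of $\tau^{t-1}$.
A second, in a common scaling of the variables of $P$, extracts its component of degree $\deg P$.
Each uses $\deg f+1$ points.
\end{proof}

The $t\times t$ determinant has a homogeneous ABP with $O(t^3)$ vertices~\cite{MV97}.
This proves the first part of Theorem~\ref{thrm:main_oracle}.
The second part uses the fact that Theorem~\ref{thrm:frobenius} holds modulo $\mathfrak b_q$.

\begin{thrm}\label{thrm:oracle_no}
Let $f$ be the $p$-th power of any polynomial over $\F$.
If an $f$-oracle circuit of size $s$ and product-depth $\Delta$ approximately computes the $t\times t$ determinant, then $s\geq2^{t^{\Omega_\Delta(1)}}$.
\end{thrm}

\begin{proof}
We may assume that $t$ is large.
Let $d=\lfloor(t-1)^{1/6}/8\rfloor$, and substitute for the input the matrix $W$ of~\eqref{eq:valiant}, with $P=P_d$ and $R=t-1$.
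We obtain an oracle circuit of size $O(s\ell)$ computing $1+P_d+\e E$.

The output of each oracle gate is a $p$-th power in $\F(\e)[\ox,\oy]$.
It is therefore congruent to a scalar modulo $\mathfrak b_1$, the ideal generated by the squares of the variables.
Replacing each oracle gate by this scalar changes the value of no gate modulo $\mathfrak b_1$.
The resulting circuit has no oracle gates, and Theorem~\ref{thrm:frobenius} with $q=1$ gives $s\geq d^{-O(1)}\exp(d^\gamma/10)$.
\end{proof}

\section{Pfaffian Ideals}\label{sec:pfaff}

Theorem~\ref{thrm:det} assumes only that $f$ vanishes on low-rank matrices, so the Pfaffian case reduces to it.

\begin{cor}\label{cor:pfaff}
If $f\in I^{\mathrm{pfaff}}_{2n,2r}$ is nonzero and $(s,\Delta)$-easy, then $r\leq\nu_q(f)+(q\log s)^{O_\Delta(1)}$ for every $q$.
\end{cor}

\begin{proof}
Let $Z=(z_{i,j})$ be a $2n\times2n$ matrix of variables, and regard $f$ as a polynomial in the $z_{i,j}$ with $i<j$.
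The polynomial $\widehat f(Z)=f(Z-Z^\top)$ is $(O(s),\Delta)$-easy.
If $Z$ has rank less than $r$, then $Z-Z^\top$ is alternating of rank less than $2r$, so $\widehat f(Z)=0$.

Extend a lexicographic order attaining $\nu_q(f)$ by placing the remaining variables last.
The leading term of $z_{i,j}-z_{j,i}$ is then $z_{i,j}$ for $i<j$.
So $\widehat f$ has the same leading term as $f$, and $\nu_q(\widehat f)\leq\nu_q(f)$.
Now apply Theorem~\ref{thrm:det} to $\widehat f$.
\end{proof}

\section{Hitting Sets}\label{sec:pit}

Andrews and Forbes obtain a short seed by composing the low-rank generator with itself.
Composition increases the individual degree, so we use a design instead.

\subsection{The Generator}

Let $s\geq N$.
For a large constant $c_0=c_0(\Delta)$, put $d=\lceil(q\log s)^{c_0}\rceil$ and $m=(8d)^6+1$.
Choose a prime $\pi$ with $m^2\leq\pi\leq2m^2$ and a set $\Omega\subseteq\F_\pi$ of size $m^2$.
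Let $S_1,\dots,S_N\subseteq\Omega\times\F_\pi$ be the graphs over $\Omega$ of $N$ distinct polynomials of degree at most $\log N$.
Then $|S_i|=m^2$, and $|S_i\cap S_j|\leq\log N$ for $i\neq j$.

Introduce one seed for each element of $\Omega\times\F_\pi$, and arrange the seeds indexed by $S_i$ in an $m\times m$ matrix $Y_i$.
For $J\subseteq\{1,\dots,N\}$, take further seeds $\xi_i$ for $i\in J$, and define
\[
\G^J_i=\begin{cases}\det Y_i+\xi_i&\text{if }i\in J,\\ \det Y_i&\text{if }i\notin J.\end{cases}
\]
This map has at most $2m^4+|J|$ seeds, and its coordinates are multilinear.

\begin{lem}\label{lem:generator}
Let $f\in\F[z_1,\dots,z_N]$ be nonzero and $(s,\Delta)$-easy.
Suppose $J$ contains the index of every variable with exponent at least $pq$ in some lexicographic leading monomial of $f$.
Then $f\circ\G^J\neq0$.
\end{lem}

\begin{proof}
Suppose not.
Lemma~\ref{lem:hybrid} gives an index $i\notin J$ and an $(s,\Delta)$-easy polynomial $g$ with
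\begin{equation}\label{eq:generator}
g(\G^J+\tau\mathbf e_i)=\tau^t\Psi,\qquad1\leq t<pq,\qquad\Psi|_{\tau=0}\neq0.
\end{equation}
Choose values for the seeds at which both $\Psi|_{\tau=0}$ and $\det Y_i$ are nonzero.
Let $Y^0$ be the resulting value of $Y_i$, and put $\delta=\det Y^0$.

In~\eqref{eq:generator}, fix all seeds outside $Y_i$ to the chosen values, and substitute
\[
Y_i\mapsto Y^0W,\qquad\tau\mapsto\delta(\tau-P_d),
\]
where $W$ is the matrix of~\eqref{eq:valiant} for $P_d$ with $R=m-1$.
Since $W(0)=I$, the right side becomes $(\tau-P_d)^tH$ with $H(0)\neq0$.

On the left side, the $i$-th input of $g$ becomes $\delta(1+P_d)+\delta(\tau-P_d)=\delta(1+\tau)$.
Every other input becomes a multilinear polynomial in at most $\log N$ entries of $Y^0W$.
It is thus a linear combination of at most $N$ products of affine forms.
So $(\tau-P_d)^tH$ is $((sd)^{O(1)},\Delta+1)$-easy, with an absolute constant in the exponent.
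Corollary~\ref{cor:multiple} gives $d\leq(q\log s)^{O_\Delta(1)}$, which is false when $c_0$ is large enough.
\end{proof}

\subsection{From the Generator to a Hitting Set}

\begin{thrm}\label{thrm:hitting}
Let $T\subseteq\F$ have $s^\Delta+1$ elements.
Let $\mathcal H$ be the set of values of the maps $\G^J$ with $|J|\leq k$, as all seeds range over $T$.
Then $|\mathcal H|\leq s^{ck}\cdot2^{(q\log s)^c}$ for a constant $c=c(\Delta)$.
Every nonzero $(s,\Delta)$-easy polynomial $f\in\F[z_1,\dots,z_N]$ with $\nu_q(f)\leq k$ is nonzero at some point of $\mathcal H$.
\end{thrm}

\begin{proof}
By Lemma~\ref{lem:generator}, $f\circ\G^J\neq0$ for some $J$ with $|J|\leq k$.
This polynomial has individual degree at most $\deg f\leq s^\Delta$, so it does not vanish on the whole grid.
Finally, $|\mathcal H|\leq(N+1)^k(s^\Delta+1)^{2m^4+k}$.
\end{proof}

Each point of $\mathcal H$ is obtained by evaluating $N$ determinants of order $m$.
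The set $T$ may be taken in the smallest finite field of characteristic $p$ with more than $s^\Delta$ elements.

\begin{cor}\label{cor:hitting}
Let $s\geq N$.
The nonzero $(s,\Delta)$-easy polynomials in $N$ variables of individual degree at most $b$ have an explicit hitting set of size at most $2^{(b\log s)^c}$.
Those of total degree at most $D$ have one of size $2^{O(D^{1-1/(c+1)}\log^cs)}$.
\end{cor}

\begin{proof}
For the first claim, take $k=0$, and let $q$ be the largest power of $p$ not exceeding $b$.
For the second, let $q$ be the largest power of $p$ not exceeding $D^{1/(c+1)}$.
Then $\nu_q(f)\leq D/(pq)\leq D^{c/(c+1)}$, so we may take $k=\lfloor D^{c/(c+1)}\rfloor$.
\end{proof}

\section{Conclusions and Open Questions}

In characteristic $p$, the reduction from the determinant to an arbitrary nonzero member of a determinantal ideal breaks down at individual degree $p$.
The hardness of the ideal, and the existence of subexponential-size hitting sets, persist far beyond that point, because Frobenius powers can be shown to be hard directly.
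We end with three questions.

\begin{enumerate}
\item Are there explicit hitting sets of size $2^{s^{o(1)}}$ for all constant-depth circuits of size $s$ in small characteristic?
We do not prove this, since Theorem~\ref{thrm:frobenius} says nothing once $q\geq d^\gamma$.
Some lower bound for much larger $q$ is necessary.
Indeed, any set of fewer than $2^m$ points in $\F^m$ is annihilated by a nonzero multilinear polynomial, and hence by all its Frobenius powers.

\item Can the loss in $q$ be made independent of the depth?
A lower bound of the form $\exp((d/q)^{\Omega_\Delta(1)})$ for $P_d^q$ would be a natural next step.

\item Does some family in $\mathbf{VNP}$ have $p$-th powers that require general circuits of superpolynomial size in characteristic $p$?
We do not know how to deduce this from the recent lower bounds for general circuits, even for $p=2$.
\end{enumerate}

\begin{thebibliography}{BKRRSS25}

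\bibitem[AGKST23]{AGKST23}
P.~Amireddy, A.~Garg, N.~Kayal, C.~Saha, and B.~Thankey.
Low-depth arithmetic circuit lower bounds: bypassing set-multilinearization.
In \emph{ICALP}, 2023.

\bibitem[And20]{And20}
R.~Andrews.
Algebraic hardness versus randomness in low characteristic.
In \emph{CCC}, 37:1--37:32, 2020.

\bibitem[AF22]{AF22}
R.~Andrews and M.~A. Forbes.
Ideals, determinants, and straightening: proving and using lower bounds for polynomial ideals.
In \emph{STOC}, 389--402, 2022.

\bibitem[BKRRSS25]{BKRRSS25}
S.~Bhattacharjee, M.~Kumar, S.~S. Rai, V.~Ramanathan, R.~Saptharishi, and S.~Saraf.
Closure under factoring from a result of Furstenberg.
arXiv:2506.23214, 2025.

\bibitem[CKS19]{CKS19}
C.-N. Chou, M.~Kumar, and N.~Solomon.
Closure results for polynomial factorization.
\emph{Theory of Computing}, 15:1--34, 2019.

\bibitem[DG25]{DG25}
A.~Dey and Z.~Guo.
Debordering closure results in determinantal and Pfaffian ideals.
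arXiv preprint, November 2025.

\bibitem[DSY09]{DSY09}
Z.~Dvir, A.~Shpilka, and A.~Yehudayoff.
Hardness-randomness tradeoffs for bounded depth arithmetic circuits.
\emph{SIAM Journal on Computing}, 39(4):1279--1293, 2009.

\bibitem[For24]{For24}
M.~A. Forbes.
Low-depth algebraic circuit lower bounds over any field.
In \emph{CCC}, 2024.

\bibitem[Gro20]{Grochow20}
J.~A. Grochow.
Complexity in ideals of polynomials: questions on algebraic complexity of circuits and proofs.
\emph{Bulletin of the EATCS}, 131, 2020.

\bibitem[KI04]{KI04}
V.~Kabanets and R.~Impagliazzo.
Derandomizing polynomial identity tests means proving circuit lower bounds.
\emph{Computational Complexity}, 13:1--46, 2004.

\bibitem[Kal89]{Kal89}
E.~Kaltofen.
Factorization of polynomials given by straight-line programs.
In \emph{Randomness and Computation}, 375--412, 1989.

\bibitem[Kay12]{Kay12}
N.~Kayal.
An exponential lower bound for the sum of powers of bounded degree polynomials.
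ECCC TR12-081, 2012.

\bibitem[LST25]{LST25}
N.~Limaye, S.~Srinivasan, and S.~Tavenas.
Superpolynomial lower bounds against low-depth algebraic circuits.
\emph{Journal of the ACM}, 72(4):1--35, 2025.

\bibitem[MV97]{MV97}
M.~Mahajan and V.~Vinay.
Determinant: combinatorics, algorithms, and complexity.
\emph{Chicago Journal of Theoretical Computer Science}, Article 5, 1997.

\bibitem[NW94]{NW94}
N.~Nisan and A.~Wigderson.
Hardness vs randomness.
\emph{Journal of Computer and System Sciences}, 49(2):149--167, 1994.

\bibitem[Raz26]{Raz26}
R.~Raz.
Exponential lower bounds for non-commutative circuits.
arXiv:2612.06725, 2026.

\bibitem[SW01]{SW01}
A.~Shpilka and A.~Wigderson.
Depth-3 arithmetic circuits over fields of characteristic zero.
\emph{Computational Complexity}, 10:1--27, 2001.

\bibitem[Val79]{Val79}
L.~G. Valiant.
Completeness classes in algebra.
In \emph{STOC}, 249--261, 1979.

\end{thebibliography}

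\end{document}
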